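\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,lmodern}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{thmnonnum}{Theorem}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\K{\mathcal K}
\newcommand\Kr{\widetilde{\mathcal K}}
\newcommand\G{\mathcal G}
\newcommand\X{\mathcal X}
\newcommand\Y{\mathcal Y}
\newcommand\Sym{\mathfrak S}
\newcommand\rk{\operatorname{rank}}
\newcommand\Aut{\operatorname{Aut}}

\title{Almost all configuration space integrals vanish\\ on the space of classical knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Configuration space integrals map graph cohomology to the cohomology of the space of long knots in $\R^3$. In degree zero this map is injective and produces all Vassiliev invariants. We prove that it kills almost everything in higher degrees. For large $n$, the order $n$ part of graph cohomology has dimension at least $n!/7^n$, while its image has dimension at most $(Cn\log\log n/\log n)^n$. The proof combines propagators adapted to tori in the knot complement with a new upper bound for graph homology. This bound also shows that there are at most $(Cn/\log n)^n$ linearly independent Vassiliev invariants of order $n$. Earlier bounds had the form $c^n\,n!$.
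\end{abstract}

\section{Introduction}

\textbf{Cohomology classes from configuration space integrals}

The perturbative expansion of Chern--Simons theory assigns to a knot a series of integrals indexed by unitrivalent graphs. By work of Bott and Taubes \cite{BT}, Altsch\"uler and Freidel \cite{AF} and D.~Thurston \cite{Th}, this series is a universal Vassiliev invariant. In particular, every nonzero weight system gives a nonzero knot invariant, as Kontsevich \cite{Ko} had proved with a different integral.

Knot invariants are the degree zero cohomology of the space of knots, and Vassiliev's programme \cite{Va} concerns all degrees. Cattaneo, Cotta-Ramusino and Longoni \cite{CCL} showed that graphs with vertices of arbitrary valence give differential forms on the space of knots in $\R^d$, for $d\geq4$, and that graph cocycles give closed forms. In these dimensions, graph cohomology is known to be the right answer: it is isomorphic to the real cohomology of the space of long knots modulo immersions \cite{LT,LTV}.

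\medskip\noindent\textbf{Codimension two}

In codimension two the integrals still make sense, and the basic problem is to find out what they detect. For long knots $\R^j\hookrightarrow\R^{j+2}$, Leturcq \cite{Le} computed the one-loop integrals, which are the Bott--Cattaneo--Rossi invariants, in terms of Alexander polynomials. For $j\geq2$, Yoshioka \cite{Yo} and Irikura \cite{Ir} detected families of knots using unitrivalent graphs with more loops. For classical knots, Sakai \cite{Sa} proved that the first cocycle that is not unitrivalent gives a nonzero class in degree one.

All these results are nonvanishing results. They leave open whether Kontsevich's theorem extends to higher degrees: does every nonzero graph cohomology class give a nonzero cohomology class of the space of classical knots?

\medskip\noindent\textbf{Results of this article}

We show that the answer is no, and that nonvanishing is the exception. Let $\G_n$ be the complex of diagrams of order $n$. Let $\Kr$ be the space of long knots in $\R^3$ equipped with a parallelization of $\R^3$ in which their tangent direction is constant. As in \cite{Le}, such a parallelization removes the anomalous boundary terms. The space $\Kr$ retracts onto the usual space of long knots, and configuration space integrals define linear maps
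\[Z_{n,k}\colon H_k(\Kr;\R)\longrightarrow H_k(\G_n).\]
The transpose of $Z_{n,k}$ sends a graph cohomology class to its integral.

\begin{thmnonnum}[Theorem \ref{main}]
There is a constant $C$ such that, for all large $n$,
\[\sum_k\rk Z_{n,k}\leq\left(\frac{Cn\log\log n}{\log n}\right)^n
\qquad\text{and}\qquad
\sum_k\dim H_k(\G_n)\geq\frac{n!}{7^n}.\]
\end{thmnonnum}

Thus the proportion of order $n$ graph cohomology that survives on classical knots tends to zero faster than any exponential. Two independent estimates explain this. In high degree, every cycle of knots is built from Dehn twists along many disjoint tori, and these tori confine the graph cycle to a small subspace (Theorem \ref{top}). In low degree, graph homology is itself small (Theorem \ref{alg}).

The proof compares dimensions and does not exhibit a particular vanishing cocycle. It concerns the classes defined by integrals. We do not compare them with the classes that Vassiliev defines through the discriminant.

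\medskip\noindent\textbf{An application: the number of Vassiliev invariants}

Chmutov and Duzhin \cite{CD} bounded the number of independent Vassiliev invariants of order $n$ by $(n-1)!$. This was improved by Stoimenow \cite{St}, by Bollob\'as and Riordan \cite{BR}, and by Zagier \cite{Za}, whose bound
\[O\big(\sqrt n\,(6/\pi^2)^n\,n!\big)\]
is to our knowledge the best one so far. The degree zero case of Theorem \ref{alg} gains more than any exponential factor.

\begin{thmnonnum}[Corollary \ref{vass}]
For $n\geq2$, the space of real Vassiliev knot invariants of order at most $n$ has dimension at most $(Cn/\log n)^n$.
\end{thmnonnum}

\noindent\textbf{Structure of this article}

Section \ref{Sdef} defines $Z_{n,k}$, states the estimates and derives the main theorem from them. Section \ref{Scomp} bounds the rank of $Z_{n,k}$, assuming two lemmas. Section \ref{Salg} contains the estimates on graph homology, and can be read right after Section \ref{Sdef}. The first of the two lemmas, which describes the homology of $\Kr$, is deduced from work of Hatcher and Budney in Section \ref{Sgen}. The second one, which provides the propagators, is proved in Section \ref{Sprop}.

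Several ideas come from earlier work. Propagators that split as products near a surgery region go back to Kuperberg and Thurston \cite{KT} and Lescop \cite{Les}. We ask for such a splitting along a whole sequence of nested regions, following the admissible propagators of \cite{Le}. Sliding legs along a subgraph is the mechanism of Bar-Natan's Poincar\'e--Birkhoff--Witt theorem \cite{BN} and of \cite{TW}. The lower bound comes from a formula of Turchin \cite{Tu}. Borinsky \cite{Bo} obtained growth of the same kind for graphs without legs.

\section{Definition of $Z_{n,k}$ and main statements}\label{Sdef}

Homology has real coefficients. The letter $C$ denotes an absolute constant, whose value may change from one occurrence to the next.

\subsection{Diagrams}

\begin{df}
A \emph{diagram} is a finite graph $\Gamma$, possibly with loops and multiple edges, whose vertex set $V$ is split into
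\begin{itemize}
\item a totally ordered set $V_K$ of \emph{knot vertices}, of valence at least $1$,
\item a set $V_f$ of \emph{free vertices}, of valence at least $3$.
\end{itemize}
Every component of $\Gamma$ must contain a knot vertex. If $\Gamma$ has $e(\Gamma)$ edges, its \emph{order} and its \emph{degree} are
\[n=e(\Gamma)-|V_f|,\qquad k=2e(\Gamma)-3|V_f|-|V_K|=2n-|V|.\]
\end{df}

The valence conditions give $k\geq0$. Hence a diagram of order $n\geq1$ has at most $2n$ vertices and $3n$ edges, and $k<2n$.

An \emph{orientation} of $\Gamma$ is an ordering of $V$ together with a direction on each edge. Exchanging two vertices or reversing an edge changes its sign. Let $\G_{n,k}$ be the vector space spanned by the oriented diagrams of order $n$ and degree $k$, modulo isomorphisms and this sign rule. A diagram with a loop is zero in $\G_{n,k}$.

The differential $\partial\colon\G_{n,k}\to\G_{n,k-1}$ is the sum, with the usual signs \cite{LT}, over all ways to split a vertex and share out its half-edges so as to obtain a diagram. There are three kinds of splittings:
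\begin{itemize}
\item a free vertex becomes two free vertices joined by a new edge;
\item a knot vertex becomes a knot vertex and a free vertex joined by a new edge;
\item a knot vertex becomes two consecutive knot vertices.
\end{itemize}
Call the resulting complex $\G_n$. Its homology $H_0(\G_n)$ is the space $\mathcal A_n$ of Jacobi diagrams on a line modulo the AS, IHX and STU relations \cite{BN}.

\subsection{Rectified long knots}

A \emph{long knot} is an embedding $\psi\colon\R\hookrightarrow\R^3$ that maps $[-1,1]$ into the unit ball and satisfies $\psi(s)=(0,0,s)$ for $|s|\geq1$. Let $\K$ be the space of long knots. A \emph{parallelization} is a trivialization $\tau$ of $T\R^3$ that is standard outside the ball of radius $2$. The pair $(\psi,\tau)$ is \emph{rectified} if $\tau^{-1}(\psi'(s))$ is a positive multiple of $e_3=(0,0,1)$ for all $s$. Let $\Kr$ be the space of rectified pairs. The projection $\Kr\to\K$ has a section (Lemma \ref{product}), so a class that vanishes on $\Kr$ vanishes on $\K$ for every choice of section.

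A \emph{family} over a compact manifold $B$ is a smooth bundle $E\to B$ with fiber $\R^3$, trivialized outside the unit ball, with a rectified pair in each fiber depending smoothly on the base point. By Hatcher's proof of the Smale conjecture \cite{Ha1}, a family determines a homotopy class of maps $B\to\Kr$.

\subsection{Propagators and definition of $Z_{n,k}$}

Let $C_2(\R^3)$ be the usual compactification of the space of pairs of distinct points of $\R^3$ \cite{Les,Le}. Its boundary consists of the \emph{diagonal face} and of faces at infinity. A parallelization defines a Gauss map $G_\tau\colon\partial C_2(\R^3)\to S^2$, which gives the direction from the first point to the second. Let $\omega_{S^2}$ be the round area form of total area one. A form on a space of pairs is \emph{antisymmetric} if exchanging the two points changes its sign.

\begin{df}
A \emph{propagator} of a family $E\to B$ is a closed antisymmetric $2$-form $\omega$ on the fiberwise configuration space $C_2(E)$, whose restriction to the fiberwise boundary is $G_\tau^*\omega_{S^2}$.
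\end{df}

Since $H^j(C_2(\R^3),\partial C_2(\R^3))=0$ for $j\leq3$, propagators exist, and a propagator given over $\partial B$ extends over $B$.

Let $\Gamma$ be an oriented diagram without loops. Let $C_\Gamma(E)\to B$ be the compactified bundle of injections of $V$ into the fibers that place $V_K$ on the knot in the given order \cite{BT,Les}. Its fibers are oriented by the ordering of $V$. Each edge $e$ gives a map $p_e\colon C_\Gamma(E)\to C_2(E)$. Let $I(\Gamma)$ be the integral of $\bigwedge_ep_e^*\omega$ along the fibers. It is a form on $B$ whose degree is the degree of $\Gamma$.

\begin{prop}
The map $I$ is a cochain map from the dual of $\G_n$ to $\Omega^*(B)$. The induced map in cohomology is independent of $\omega$ and natural in $B$.
\end{prop}

\begin{proof}
We recall the standard use of Stokes' theorem \cite{BT,CCL}. A codimension one face of $C_\Gamma(E)$ is given by a set $A$ of vertices that collide or go to infinity. Suppose that $A$ contains $f$ free vertices and $u$ knot vertices.

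At infinity, the edges that meet $A$ give a form of degree at least $3f+u$, pulled back from a space of dimension $3f+u-1$. This form is zero.

At a collision, the rectified parallelization identifies the interior of the face with that of $C_{\Gamma/A}(E)\times S_A$. Here $S_A$ is the space of configurations of $A$ in $\R^3$, with the knot vertices on the vertical axis, modulo translations and dilations. Its dimension is at most $3f+u-2$. The edges of the subgraph $\Gamma_A$ spanned by $A$ give a form on $S_A$, and the face contributes through the integral of this form.

Assume $|A|\geq3$. If $\Gamma_A$ has an isolated vertex or a univalent free vertex, this vertex can move without changing any edge direction, and the integral is zero. If a free vertex at $x$ is bivalent in $\Gamma_A$, with neighbors at $y$ and $z$, the involution $x\mapsto y+z-x$ shows that the integral is zero. In the remaining case the form has degree at least $3f+u>\dim S_A$.

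If $|A|=2$, the integral is $\pm1$ for a single edge with a free end, and for two consecutive knot vertices that are not joined by an edge. It is zero otherwise. This gives the transpose of $\partial$. For independence of $\omega$, apply the result to $B\times[0,1]$.
\end{proof}

The proposition defines a map from the dual of $H_k(\G_n)$ to $H^k(\Kr)$, and $Z_{n,k}$ is its transpose. If $B$ is closed, oriented and of dimension $k$, then $Z_{n,k}[B]$ is the class of the cycle
\begin{equation}\label{cycle}
z(E,\omega)=\sum_\Gamma\frac1{|\Aut\Gamma|}\left(\int_{C_\Gamma(E)}\bigwedge_ep_e^*\omega\right)\Gamma\ \in\ \G_{n,k}.
\end{equation}

\subsection{Three estimates and the main theorem}

In Section \ref{Scomp} we prove the following estimate.

\begin{theo}\label{top}
For all $n\geq1$ and $k\geq0$, we have $\rk Z_{n,k}\leq C^n\,n^{\,n-k/8}$.
\end{theo}

The next two statements are proved in Section \ref{Salg}.

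\begin{theo}\label{alg}
For all $n\geq2$ and $k\geq0$,
\[\dim H_k(\G_n)\leq C^n\left(k+\frac n{\log n}\right)^n.\]
\end{theo}

\begin{prop}\label{low}
For all large $n$, we have $\sum_k\dim H_k(\G_n)\geq n!/7^n$.
\end{prop}

\begin{theo}\label{main}
For all large $n$,
\[\sum_k\rk Z_{n,k}\leq\left(\frac{Cn\log\log n}{\log n}\right)^n,
\qquad
\frac{\sum_k\rk Z_{n,k}}{\sum_k\dim H_k(\G_n)}\leq\left(\frac{C\log\log n}{\log n}\right)^n.\]
In particular, for every large $n$, some nonzero graph cohomology class of order $n$ has zero integral on every cycle of long knots in $\R^3$.
\end{theo}

\begin{proof}
Set $k_0=8n\log\log n/\log n$. For $k\leq k_0$, use Theorem \ref{alg}. For $k\geq k_0$, Theorem \ref{top} bounds the rank by $(Cn/\log n)^n$. Only degrees $k<2n$ occur, so the first inequality follows. The second one follows from Proposition \ref{low}.
\end{proof}

\begin{cor}\label{vass}
For $n\geq2$, both $\mathcal A_n$ and the space of real Vassiliev knot invariants of order at most $n$ have dimension at most $(Cn/\log n)^n$.
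\end{cor}

\begin{proof}
Take $k=0$ in Theorem \ref{alg}. The invariants of order at most $n$, modulo those of order at most $n-1$, embed in the dual of $\mathcal A_n$ \cite{BN}.
\end{proof}

\subsection{Counting graphs}

Both upper bounds use the following way of encoding a graph. Vertices and half-edges may carry marks from a fixed finite set.

\begin{lm}\label{count}
Consider a connected marked graph with at most $s$ edges, where $s\geq1$. Choose a spanning tree, and choose one end of each edge outside this tree. The graph is determined by one of at most $C^s$ marked rooted planar trees, together with the vertices at which the chosen ends lie. In particular, at most $C^ss^b$ such graphs have first Betti number $b$.
\end{lm}

\begin{proof}
Detach the chosen ends and mark them. The result is a tree with at most $s$ edges. Choose a root and a planar embedding. There are at most $4^s$ rooted planar trees with $s$ edges, and the planar structure numbers the vertices.
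\end{proof}

\section{Computing $Z_{n,k}$ from admissible propagators}\label{Scomp}

Fix $n\geq1$ and $k<2n$, and set $N=2n+1$.

\subsection{Twist families and boxes}

Let $T\times[0,1]\subset\R^3$ be a collar of a torus $T\cong\R^2/\Z^2$. A \emph{twist} along $T$ is a diffeomorphism $(u,t)\mapsto(u+\beta(t)\nu,t)$, extended by the identity. Here $\nu\in\Z^2$, and $\beta$ equals $0$ near $0$ and $1$ near $1$. Let $D_*$ be the ball of radius $\frac14$ centered at $(0,0,\frac32)$.

\begin{df}
A \emph{twist family} is a family over $B=(S^1)^k$ of the following form. Each coordinate of $B$ has a \emph{site}, and the sites are disjoint. A site is either $D_*$, or a collar of a torus that lies in the open unit ball and misses the knot. Over a collar, $E$ is the mapping torus of a twist, pulled back by the corresponding coordinate. Elsewhere $E$ is a product, and the knot is constant. The parallelization is constant outside compact subsets of the interiors of the sites. In each site, it depends only on the corresponding coordinate.
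\end{df}

In Section \ref{Sgen}, we prove the following lemma.

\begin{lm}\label{gen}
The classes of twist families span $H_k(\Kr)$.
\end{lm}

Fix a twist family. It involves $m\geq k-1$ tori. Each of them bounds a compact region of $\R^3$ that misses the knot, and we include the collar in this region. By Alexander duality, the region has the homology of a circle. Two such regions are disjoint or nested, so the tori form a rooted forest.

Suppose that we keep some of the tori. A \emph{box} is either a kept torus $a$, with region $X_a$, or the root $0$, with region $\R^3$. The boxes form a rooted tree. Assign each coordinate of $B$ to the smallest box whose region contains its site, so that $B=\prod_vB_v$. Let $d_v=\dim B_v$, and let $q_v$ be the number of children of $v$. A box $v\neq0$ is \emph{good} if $d_v>q_v$.

\begin{lm}\label{good}
The kept tori can be chosen so that at least $m/8$ boxes are good.
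\end{lm}

\begin{proof}
If the forest has at least $m/4$ leaves, keep all the tori. Every leaf is good.

Otherwise, fewer than $m/4$ tori have two or more children, and more than $m/2$ have exactly one. So there are more than $m/4$ pairs $(a,b)$ in which $b$ is the only child of $a$, and $b$ has at most one child. These pairs form paths, so we can select more than $m/8$ disjoint ones. Keep all the tori except the $b$ of the selected pairs. For a selected pair, the child of $b$, if any, is kept. Hence $d_a=2$ and $q_a\leq1$.
\end{proof}

Make such a choice, and order the children of each box. The \emph{shape} of the family is the resulting planar rooted tree with the integers $d_v$. There are at most $C^n$ shapes.

\subsection{Admissible propagators}

For each box $a\neq0$, choose a \emph{neck} $\partial X_a\times[-3,N+3]$ just outside $X_a$. The necks lie in the open unit ball, and they avoid each other, the knot and the interiors of the sites. Let $t_a$ be the neck coordinate, extended by $-3$ on $X_a$ and by $+\infty$ beyond the neck. Set $X_a(r)=\{t_a\leq r\}$.

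A \emph{cut} is a collection $r=(r_a)_{a\neq0}$ of integers with $0\leq r_a<N$. Given a cut, set
\[W_0=\R^3,\qquad W_a=X_a(r_a),\qquad U_v=W_v\cap\bigcap_{a\text{ child of }v}\{t_a\geq r_a+1\}.\]
We use the same letters for the corresponding parts of $E$. The part $U_v$ is pulled back from a bundle over $B_v$. Call a form \emph{$v$-local} if it depends only on points of $U_v$ and on the parameters in $B_v$, that is, if it is pulled back from the corresponding configuration bundle over $B_v$.

\begin{df}\label{adm}
A propagator $\omega$ is \emph{admissible} if there are $1$-forms $\eta_a$ on the parts $X_a(N)$ of $E$ such that the following conditions hold for every cut.
\begin{enumerate}
\item The form $\eta_a$ is $a$-local on $U_a$. For each child $b$ of $a$, we have $\eta_a=c_b\eta_b+\kappa_b$ on $W_b$, with $c_b\in\R$ and $\kappa_b\in\Omega^1(B_a)$.
\item For $x$ and $y$ in $\bigcup_vU_v$, we have
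\[\omega(x,y)=\sum_{v\,:\,x,y\in W_v}\omega^{[v]}(x,y).\]
Here $\omega^{[v]}$ is a smooth antisymmetric $2$-form on the relevant part of $C_2(E)$, and, for children $a$ and $b$ of $v$, possibly equal:
\begin{itemize}
\item if $x,y\in U_v$, then $\omega^{[v]}$ is $v$-local;
\item if $x\in W_a$ and $y\in U_v$, then $\omega^{[v]}=\eta_a(x)\wedge\alpha(y)+\beta(y)$, where $\alpha$ and $\beta$ are $v$-local;
\item if $x\in W_a$ and $y\in W_b$, then $\omega^{[v]}$ is a combination of $1$, $\eta_a(x)$, $\eta_b(y)$ and $\eta_a(x)\wedge\eta_b(y)$ with coefficients in $\Omega^*(B_v)$.
\end{itemize}
\end{enumerate}
\end{df}

In Section \ref{Sprop}, we prove the following lemma.

\begin{lm}\label{exist}
Every twist family, with any choice of boxes and necks, has an admissible propagator.
\end{lm}

\subsection{A product formula}

Let $\omega$ be admissible. A configuration of a diagram of order $n$ has fewer than $N$ points. So, for each $a$, some interval $(r,r+1)$ with $r\in\{0,\dots,N-1\}$ contains no value of $t_a$. Let $r_a$ be the first such $r$. This assigns a cut to the configuration, and every vertex lies in exactly one $U_v$. The condition that $r_v$ be the \emph{first} such integer involves only the vertices in $U_v$. Thus, up to sets of measure zero, $C_\Gamma(E)$ is a disjoint union of products, with one factor over each $B_v$. These products are indexed by the cut and by the placement of the vertices in boxes.

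On each product, expand every edge form by condition 2 of Definition \ref{adm}, then expand the forms $\eta_a$ by condition 1. A term of the expansion has the following description. Each edge has an \emph{apex}, which is the box $v$ of the chosen summand $\omega^{[v]}$. If an end of the edge lies in a box $u\neq v$, it is joined to the apex by a \emph{strand}, which crosses the necks on the way from $v$ down to $u$. At each neck the strand has a \emph{type}, which is $\eta$ or $1$.
\begin{itemize}
\item The type at the first neck records the term chosen in $\omega^{[v]}$.
\item From one neck to the next one $b$, the type $1$ is preserved. The type $\eta$ is either preserved, with a factor $c_b$, or \emph{turns} into $1$, with a factor $\kappa_b$.
\item On arrival, the strand carries the form $\eta_u$ or $1$, according to its type.
\end{itemize}
Since $\kappa_b\wedge\kappa_b=0$, we may assume that at most one strand turns at each neck.

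\begin{df}
The \emph{datum} $D$ of a term consists of the set of necks where a strand turns, and of the following graph $D_v$ for each box $v$. Its vertices are those placed in $U_v$, and its edges are those with apex $v$. An end of such an edge that does not lie in $U_v$ is left unattached. It is called a \emph{down-leg}, and is labeled by the first neck and the first type of its strand. We also record, at each vertex, the strands that arrive there, with their last types. We call them \emph{up-legs}, and do not count them as edges.

The \emph{weight} $w_v$ is the number of edges of $D_v$ minus the number of its free vertices. Weights of components of $D_v$ are defined in the same way.
\end{df}

Every edge has one apex and every vertex lies in one box, so
\begin{equation}\label{weights}
\sum_vw_v=n.
\end{equation}
The datum forgets which down-leg is connected to which up-leg. The next lemma says that the integrals forget it too.

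\begin{lm}\label{prodformula}
We have $z(E,\omega)=\sum_DJ(D)\,g(D)$, where $J(D)$ is a real number, and $g(D)\in\G_{n,k}$ depends only on $D$ and on the shape.
\end{lm}

\begin{proof}
Starting from the leaves of the tree of boxes, one computes from $D$ the number of strands of each type that cross each neck. So $D$ determines the product of the scalars $c_b$ in a term. The remaining factors can be grouped into one $v$-local form for each box $v$. This form is the product of the contributions of the edges and up-legs of $D_v$, and of the forms $\kappa_b$ for the children $b$ of $v$ where a strand turns. Up to sign, it is determined by $D$ and the cut.

Fix one representative of each isomorphism class of data, with an ordering of its vertices and factors and directions on its edges. Integrate the product of the local forms, multiply by the scalars, and sum over the cuts. Call the result $J(D)$. By Fubini's theorem, every term with datum $D$ contributes $\pm J(D)$ to the integral of its diagram. The sign comes from reversing edges and from reordering forms and coordinates. It depends only on the combinatorics of the term and on the $d_v$. Let $g(D)$ be the sum of $\pm\Gamma/|\Aut\Gamma|$ over all diagrams $\Gamma$ and all terms with datum $D$. The lemma follows from \eqref{cycle}.
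\end{proof}

\begin{lm}\label{degree}
If $J(D)\neq0$, then every component of every $D_v$ has nonnegative weight, and $w_v\geq1$ for every good box $v$.
\end{lm}

\begin{proof}
Let $v\neq0$, and let $P$ be a component of $D_v$ with $e_P$ edges and $f_P$ vertices. Each edge contributes a $v$-local form of degree at most $2$. Since $\eta_v\wedge\eta_v=0$, each vertex has at most one up-leg of type $\eta$. So the form attached to $P$ has degree at most $2e_P+f_P$. No other factor involves the $3f_P$ coordinates of the vertices of $P$. Hence $2e_P+f_P\geq3f_P$, and the weight $e_P-f_P$ is nonnegative.

Now suppose that $D_v$ has $e$ edges and $f$ vertices. The whole $v$-local form, including the $\kappa_b$, has degree at most $2e+f+q_v$. It is integrated over a space of dimension $3f+d_v$. Therefore
\[2w_v\geq d_v-q_v,\]
and $w_v\geq1$ if $v$ is good.

Finally, $D_0$ has no up-legs, so its free vertices meet at least three half-edges of $D_0$. Its components therefore have nonnegative weight.
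\end{proof}

\subsection{Proof of Theorem \ref{top}}

By Lemmas \ref{gen}, \ref{exist} and \ref{prodformula}, every class in the image of $Z_{n,k}$ is represented by a cycle in the span of the vectors $g(D)$. Here the shape ranges over the shapes given by Lemma \ref{good}, and $D$ ranges over the data that satisfy the conclusion of Lemma \ref{degree}. It suffices to count these data.

Define the size $s_v$ of $D_v$ as $1+q_v$ plus the number of its vertices, edges and up-legs. Then $\sum_vs_v\leq Cn$. So there are at most $C^n$ choices for the shape, the turning necks, the sizes and the weights.

Fix these choices, and let us count the graphs $D_v$. Add one vertex for each child of $v$, and attach each down-leg to the vertex that labels it. Join the new vertices, followed by the knot vertices if $v=0$, by a marked directed path in their given order. Represent up-legs by marked pendant edges.

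The component that contains the path has first Betti number equal to the total weight of the components of $D_v$ that it contains. Any other component $P$, of size $s_P$ and weight $w_P\geq0$, has first Betti number $w_P+1$. By Lemma \ref{count}, there are at most
\[C^{s_P}s_P^{\,w_P+1}\leq(2C)^{s_P}s_v^{\,w_P}\]
possibilities for $P$. The list of the sizes and weights of the components can be chosen in at most $C^{s_v}$ ways. Altogether, the number of graphs $D_v$ is at most
\[C^{s_v}s_v^{\,w_v}\leq(Ce)^{s_v}\,w_v!\,.\]

Let $p$ be the number of boxes of positive weight. Lemmas \ref{good} and \ref{degree} give $p\geq(k-1)/8$. By \eqref{weights}, we have $\prod_vw_v!\leq(n-p+1)!$. The number of data is therefore at most $C^nn^{\,n-k/8+2}$, and the factor $n^2$ is absorbed in $C^n$.\qed

\section{Proofs of Theorem \ref{alg} and Proposition \ref{low}}\label{Salg}

In degree zero, the idea of Theorem \ref{alg} is the following. Modulo diagrams with more disjoint cycles, a diagram consists of $m$ disjoint cycles and a forest. Modulo diagrams with shorter cycles, the order of the legs along each cycle is irrelevant. What remains is a forest whose legs are colored by $m$ interchangeable colors, and there are at most $C^n(m+1)^{n-m}$ of these. In higher degrees, we replace cycles with cells in a space of flows.

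\subsection{Marking disjoint flows}

Let $G$ be a finite graph. View $H_1(G)$ as the space of flows on the edges of $G$. The hyperplanes on which the flow through an edge vanishes cut the sphere of $H_1(G)$ into cells. The \emph{support} of a cell $\sigma$ is the union of the closed edges on which its flows are nonzero. The cell is determined by its support and by the direction of the flow on each edge of the support. The support has no vertex of valence one, and its first Betti number is $1+\dim\sigma$. The mapping cone of the augmentation from the cellular chains to $\R$ has one-dimensional homology, in degree $b_1(G)$. This includes the case of a forest, whose sphere is empty.

A \emph{cell of a diagram} $\Gamma$ is a cell of the subgraph spanned by the free vertices. Let $\X_m$ be spanned by the tuples $(\Gamma,\sigma_1,\dots,\sigma_m)$, where $\Gamma$ is an oriented diagram of order $n$, and the $\sigma_j$ are oriented cells of $\Gamma$ with pairwise disjoint supports. We divide by isomorphisms and by the sign rules for orientations. The degree of a tuple is the degree of $\Gamma$ plus $\sum_j\dim\sigma_j$.

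If $\Gamma'$ is a splitting of $\Gamma$, the flows of $\Gamma$ form a subspace of the flows of $\Gamma'$, and each cell of $\Gamma$ is a union of cells of $\Gamma'$. Subdivision gives a map of cellular chain complexes. These maps are compatible with successive splittings, and they keep disjoint supports disjoint. So $\partial$ lifts to $\X_m$. Adding the cellular boundaries of the $\sigma_j$, with Koszul signs, makes $\X_m$ a chain complex, with an action of $\Sym_m$. We have $\X_0=\G_n$, and $\X_m=0$ for $m>2n$.

Applying the augmentation to the last cell gives an $\Sym_m$-equivariant chain map $\X_{m+1}\to\X_m$. Let $\Y_m$ be the complex of $\Sym_m$-coinvariants of its mapping cone.

\begin{lm}\label{filt}
We have $\dim H_k(\G_n)\leq\sum_{m\geq0}\dim H_k(\Y_m)$.
\end{lm}

\begin{proof}
Let $F_m$ be the image of $H_k(\X_m)$ in $H_k(\X_0)$ under the augmentation of all the cells. The $F_m$ decrease from $H_k(\G_n)$ to $0$. The map $H_k(\X_m)\to F_m$ is $\Sym_m$-invariant. So $F_m/F_{m+1}$ is a quotient of the coinvariants of the cokernel of $H_k(\X_{m+1})\to H_k(\X_m)$. Taking coinvariants is exact in characteristic zero, so these coinvariants embed in $H_k(\Y_m)$.
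\end{proof}

\subsection{Sliding legs}

We associate the following objects with a tuple $(\Gamma,\sigma_1,\dots,\sigma_m)$.
\begin{itemize}
\item $S$ is the union of the supports.
\item The \emph{core} $S_j$ is the support of $\sigma_j$ with its bivalent vertices erased, directed by the flow. Each of its components is a circle, or a graph with all valences at least $3$.
\item $R$ is the subgraph spanned by the free vertices that are not in $S$.
\item $P$ consists of the vertices of $R$ and of all the edges that are not in $S$. The ends of these edges that lie on $S$ or at knot vertices are detached, and are called \emph{legs}.
\end{itemize}
Fix one representative of each isomorphism class of cores, and a homogeneous basis of its cohomology.

\begin{df}
A \emph{pattern} consists of a graph $P$ and an unordered collection of $m$ cores that arise from some tuple in $\X_m$, together with a label on each leg of $P$. If the leg was at a knot vertex, its label is the symbol $K$. Otherwise, its label is a basis element of $H^*(S_j)$ supported on the component where the leg was attached. The \emph{cost} of the pattern is
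\[b_1(R)+\sum_j\big(b_1(S_j)-1\big).\]
\end{df}

\begin{lm}\label{slide}
The dimension of $H_k(\Y_m)$ is at most the number of isomorphism classes of patterns of cost at most $k$.
\end{lm}

\begin{proof}
A generator of the mapping cone is a tuple $(\Gamma,\sigma_1,\dots,\sigma_m)$ together with a cell $\rho$ of $R$, which may be empty. Filter the cone by the triple
\[\Big(-\sum_j\dim\sigma_j,\ \ \text{number of edges of }P,\ \ \text{number of vertices of the cores}\Big),\]
ordered lexicographically. This filtration is $\Sym_m$-invariant.

The boundary of a cell $\sigma_j$ increases the first entry. A splitting preserves the first entry, and it increases the second one if it creates an edge outside the supports. Suppose that it creates an edge inside a support. If each new vertex receives at least two of the old half-edges of $S$, the second entry is preserved and the third one increases. Otherwise, the splitting only slides some legs along $S$. Splitting a knot vertex into two knot vertices only slides some legs along the line. So the differential of the associated graded complex consists of the boundary of $\rho$ and of the sliding terms.

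Fix $P$ and the cores, and assign each leg to a component of a core or to the line. Before we divide by automorphisms, the corresponding summand of the graded complex is a tensor product of the following complexes, up to a shift and a sign character.
\begin{itemize}
\item The cells $\rho$ give one-dimensional homology in degree $b_1(R)$.
\item Let $G$ be a component of a core, not a circle, that carries $\ell$ legs. The combinatorial positions of the legs on $G$ are the cells of a decomposition of $G^\ell$. Sliding legs apart, or off a vertex, is the cellular coboundary. The signs agree when the edges of $S$ are directed by the flow, since ordering the sliding vertices then orients the cell. The homology is $H^*(G)^{\otimes\ell}$.
\item For a circle, positions are defined up to rotation. We obtain $H^*((S^1)^\ell/S^1)$, which embeds equivariantly in $H^*(S^1)^{\otimes\ell}$.
\item For the line, we obtain $H_c^*(\R^\ell)$, which is one-dimensional.
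\end{itemize}
Now take coinvariants under the automorphisms of $P$ and the permutations of the cores. The dimension of the result is bounded by the number of patterns. Automorphisms of the individual cores can only lower it.

Finally, diagrams have nonnegative degree, and $\dim\sigma_j=b_1(S_j)-1$. So a pattern that contributes in degree $k$ has cost at most $k$.
\end{proof}

\subsection{Proof of Theorem \ref{alg}}

\begin{lm}\label{patterns}
There are no patterns if $m>n$. If $m\leq n$, there are at most $C^n(2m+2k+1)^{n-m}$ patterns of cost at most $k$.
\end{lm}

\begin{proof}
Set $L=2m+2k+1$. Since $\dim H^*(S_j)\leq2b_1(S_j)$, a pattern of cost at most $k$ has at most $L$ available labels. Their number is also at most $Cn$.

Create one node for each label, and attach each leg of $P$ to the node of its label. For each core, join its nodes by a marked directed path in the order of the basis. Call the resulting graph $\widehat P$. It is connected, because contracting these paths gives a quotient of $\Gamma$ in which all the knot vertices are identified.

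Let $\epsilon=b_1(S)-b_0(S)\geq0$, and let $e_P$ and $f_P$ be the numbers of edges and vertices of $P$. Then $n=e_P-f_P+\epsilon$, so that
\[b_1(\widehat P)=e_P-f_P-m=n-m-\epsilon.\]
In particular, $m\leq n$.

Choose a spanning tree of $\widehat P$ that contains the marked paths and a spanning forest of $R$. Exactly $b=b_1(R)$ of the remaining edges lie in $R$, and each of the others has an end at a node. By Lemma \ref{count}, for given $b$ and $\epsilon$, there are at most $C^n(2n)^bL^{n-m-\epsilon-b}$ graphs $\widehat P$.

It remains to specify the core that corresponds to each marked path. A connected core with first Betti number $\beta$ has at most $3\beta$ edges, and $\beta\leq k+1\leq L$. By Lemma \ref{count}, there are at most $C^\beta\beta^\beta\leq(2C)^\beta L^{\beta-1}$ such cores. The sum of the numbers $\beta-1$ over all components is $\epsilon$, so the cores can be chosen in at most $C^nL^\epsilon$ ways.

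The number of patterns is thus at most $C^nL^{n-m}\max_b(2n/L)^b$. Since $b\leq k\leq L$, the last factor is at most $\max(1,2n/L)^L\leq e^{2n}$.
\end{proof}

By Lemmas \ref{filt}, \ref{slide} and \ref{patterns}, it suffices to bound $(2m+2k+1)^{n-m}$ for $m\leq n$. If $m\leq k+n/\log n$, it is at most $C^n(k+n/\log n)^n$. Otherwise it is at most $5^nm^{n-m}$, and we can write $m=\lambda n/\log n$ with $\lambda\geq1$. Then $m\geq\sqrt n$, so $m^{-m}\leq e^{-\lambda n/2}$, and
\[m^{n-m}\leq\left(\frac n{\log n}\right)^n\big(\lambda e^{-\lambda/2}\big)^n\leq\left(\frac n{\log n}\right)^n.\]
This proves Theorem \ref{alg}.\qed

\subsection{Proof of Proposition \ref{low}}

We use the following known facts \cite{LT,Tu,AT}. For odd $d\geq5$, the space $\bigoplus_{n,k}H_k(\G_n)$ is the homology of the space of long knots in $\R^d$ modulo immersions, with $H_k(\G_n)$ in degree $n(d-3)+k$. It is a free graded commutative algebra, and the diagram with a single chord is an even generator of order $1$. It has an additional Hodge grading $s$. Let $\chi_{s,n}$ be the Euler characteristic of the part of order $n$ and Hodge degree $s$. Then
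\[\sum_{s,n}\chi_{s,n}x^su^n=\prod_{\ell\geq1}\frac{\Gamma\big(E_\ell(1/u)-E_\ell(x)\big)}{(\ell u^\ell)^{E_\ell(x)}\,\Gamma\big(E_\ell(1/u)\big)},
\qquad E_\ell(y)=\frac1\ell\sum_{j\mid\ell}\mu(j)\,y^{\ell/j}.\]
In this formula $\Gamma$ is Euler's function, $\mu$ is the M\"obius function, and each factor stands for its asymptotic expansion as $u\to0^+$.

Write $E_\ell(1/u)=P_\ell(u)/(\ell u^\ell)$. The polynomial $P_\ell$ has coefficients in $\{0,\pm1\}$, and $P_\ell=1+O(u^{\ell/2})$. Differentiate at $x=0$, and use the expansion
\[\frac{\Gamma'(z)}{\Gamma(z)}\sim\log z-\frac1{2z}-\sum_{j\geq1}\frac{B_{2j}}{2j\,z^{2j}},\]
where the $B_{2j}$ are the Bernoulli numbers. This gives
\[\sum_n\chi_{1,n}u^n=\sum_{\ell\geq1}\frac{\mu(\ell)}\ell\left(-\log P_\ell+\frac{\ell u^\ell}{2P_\ell}+\sum_{j\geq1}\frac{B_{2j}}{2j}\left(\frac{\ell u^\ell}{P_\ell}\right)^{2j}\right).\]

Let $n$ be even. The term $\ell=1$ contributes $B_n/n$ to $\chi_{1,n}$. For $\ell\geq2$, only $\ell\leq2n$ and $2j\leq n/\ell$ contribute. The coefficients of order at most $n$ of $\log P_\ell$ and of $P_\ell^{-i}$, for $i\leq n$, are bounded by $C^n$. Moreover $|B_{2j}|\ell^{2j}\leq(2j\ell)^{2j}\leq n^{n/2}$. Hence
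\[\chi_{1,n}=\frac{B_n}n+O\big(C^nn^{n/2}\big).\]
Since $|B_n|\geq2\,n!/(2\pi)^n$, the total dimension of $H_*(\G_n)$ is at least $n!/6.5^n$ for large even $n$. Multiplication by the single chord is injective, which gives the bound $n!/7^n$ for large odd $n$ as well.\qed

\section{On the homology of the space of knots}\label{Sgen}

In this section, we prove Lemma \ref{gen}.

\subsection{Cycles of twists in $\K$}

Let $\psi$ be a long knot. Let $Y$ be its exterior in the unit ball, and let $G_\psi$ be the mapping class group of $Y$ relative to its boundary. We use the following description, due to Hatcher \cite{Ha2} and Budney \cite{Bu}.

\begin{theo}[Hatcher, Budney]\label{HB}
The component of $\psi$ in $\K$ is a classifying space for $G_\psi$. This group is trivial for the unknot. Otherwise, let $\psi_1,\dots,\psi_r$, with $r\geq0$, be the knots whose exteriors are glued to the piece of the JSJ decomposition of $Y$ that contains $\partial Y$. Then $G_\psi$ has a subgroup of finite index
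\[A\times G_{\psi_1}\times\dots\times G_{\psi_r},\]
where $G_{\psi_i}$ acts in the exterior of $\psi_i$, and $A$ is as follows.
\begin{itemize}
\item If $\psi$ is prime, $A$ is a free abelian group of rank one or two, generated by twists along a torus parallel to $\partial Y$.
\item If $\psi$ is composite, the outer piece is $\Sigma\times S^1$, where $\Sigma$ is a disk with $r$ holes, and $A$ is the pure braid group on $r$ strands, acting through diffeomorphisms of $\Sigma$.
\end{itemize}
\end{theo}

Twists along $k$ disjoint tori of $Y$ commute. They define a map $(S^1)^k\to\K$, whose class we call a \emph{cycle of twists}. Two twists along the same torus can be placed on parallel copies of it.

\begin{lm}\label{twists}
Cycles of twists span $H_k(\K)$.
\end{lm}

\begin{proof}
The real homology of a subgroup of finite index surjects onto that of the group. The homology of a pure braid group is spanned by the classes of tuples of Dehn twists along disjoint curves \cite{Co}. In $\Sigma\times S^1$, these become products of twists along disjoint vertical tori, some of which may be parallel to the boundary. The class of a tuple of commuting elements is multilinear in these elements. The lemma now follows from Theorem \ref{HB} and the K\"unneth formula, by induction on the number of JSJ pieces.
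\end{proof}

\subsection{Parallelizations}

Let $\mathcal H$ be the group of maps $\R^3\to GL_3^+(\R)$ that are supported in $D_*$ and preserve the ray of $e_3$ at the points of the vertical axis. It acts on $\Kr$ by changing the parallelization.

\begin{lm}\label{product}
The projection $\Kr\to\K$ has a section $s$, and $(\psi,h)\mapsto s(\psi)h$ is a weak equivalence $\K\times\mathcal H\to\Kr$. Each component of $\mathcal H$ has the real homology of a circle.
\end{lm}

\begin{proof}
On the space of all pairs $(\psi,\tau)$, the map $(\psi,\tau)\mapsto(\psi,[\tau^{-1}\psi'])$ to $\K\times\Omega S^2$ is a fibration. The space $\Kr$ is the preimage of $\K\times\{e_3\}$. The unit tangent map $\K\to\Omega S^2$ is null-homotopic \cite{Si}. Lifting a null-homotopy, starting from the standard parallelization, gives the section.

Both $\mathcal H$ and the fiber of $\Kr\to\K$ are homotopy fibers of a restriction map $\Omega^3SO(3)\to\Omega S^2$. The orbit map between them is an equivalence, since it is induced by equivalences of the two loop spaces. The long exact sequence shows that $\pi_1(\mathcal H)$ has rank one, and that the higher homotopy groups are finite. As $\mathcal H$ is a group, the last claim follows.
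\end{proof}

\begin{lm}\label{lift}
After its twists are replaced with their squares, every cycle of twists is the projection of a twist family.
\end{lm}

\begin{proof}
Start from a rectified pair $(\psi,\tau)$, and consider one twist $\phi$, with vector $\nu\in2\Z^2$. On its collar, $\tau$ differs from the flat parallelization by a map to $GL_3^+(\R)$. Homotopy classes of maps $T\to SO(3)$ are classified by $H^1(T;\Z/2)$. After a homotopy of $\tau$ near the collar, we may therefore assume that this map is a homomorphism $g\colon T\to SO(2)$, independent of $t$.

The twist preserves the flat parallelization up to a linear homotopy that is constant near the boundary of the collar. So $\phi_*\tau$ is homotopic, relative to this boundary, to the product of $\tau$ and the loop $t\mapsto g(-\beta(t)\nu)$. This loop is null-homotopic in $SO(3)$, because $\nu$ is even. A homotopy from $\tau$ to $\phi_*\tau$, supported in the collar, defines a parallelization of the mapping torus. Do this separately in each collar.
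\end{proof}

\begin{proof}[Proof of Lemma \ref{gen}]
Squaring the twists multiplies a cycle of twists by a power of $2$. By Lemmas \ref{twists}, \ref{product} and \ref{lift}, the homology of $\Kr$ is therefore spanned by the images of the maps
\[(S^1)^m\times\mathcal H\to\Kr,\qquad(b,h)\mapsto s(f(b))\,h,\]
where $f$ is the projection of a twist family $\tilde f$ whose sites are all collars. By Lemma \ref{product}, the map $s\circ f$ is homotopic to $\tilde f\cdot\varphi$ for some $\varphi\colon(S^1)^m\to\mathcal H$. So we may replace $s\circ f$ with $\tilde f$. The homology of $(S^1)^m\times\mathcal H$ is spanned by the products of a coordinate subtorus with a point or a loop in $\mathcal H$. Their images are twist families.
\end{proof}

\section{Construction of admissible propagators}\label{Sprop}

In this section, we prove Lemma \ref{exist}. We first treat the parameters of each box separately, and then assemble the resulting forms.

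\subsection{Reference forms}

Give the fibers of $E$ the metric for which the parallelization is orthonormal. For nearby points $x\neq y$, read in the parallelization the direction of the short geodesic from $x$ to $y$ at its midpoint. The pull-back $\omega_\Delta$ of $\omega_{S^2}$ is a closed antisymmetric form near the diagonal face, with the restriction required of a propagator. It depends on a coordinate of $B$ only in the site of this coordinate.

Call a form \emph{regular} if it is antisymmetric and, near the diagonal of the unit ball, it differs from $\omega_\Delta$ by a form that is smooth before the diagonal is blown up. A smooth antisymmetric form pulls back to zero on the diagonal. So a regular form has the required restriction to this part of the diagonal face.

Any propagator can be changed so as to equal $\omega_\Delta$ near the diagonal of the unit ball. Indeed, near the diagonal face, the difference is $d\gamma$ for an antisymmetric $\gamma$ that restricts to zero on the face. It suffices to subtract the differential of a cut-off of $\gamma$.

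For $a\neq0$, set $\widehat X_a=X_a(N+3)$, viewed in the fiber over the origin of $B$. Choose a closed $1$-form $\eta_a^0$ that generates $H^1(\widehat X_a)$.

\begin{lm}\label{ref}
There is a closed $2$-form $\omega_a^0$ on $C_2(\widehat X_a)$, antisymmetric and equal to $\omega_\Delta$ near the diagonal, such that
\begin{equation}\label{far}
\omega_a^0=\eta_a^0(x)\wedge\xi_a(y)+\zeta_a(y)\qquad\text{when }t_a(y)\geq t_a(x)+1,
\end{equation}
where $\xi_a$ and $\zeta_a$ are closed forms on the neck.
\end{lm}

\begin{proof}
Restrict to $\widehat X_a$ a propagator of the fiber that equals $\omega_\Delta$ near the diagonal. The set $F=\{t_a(y)\geq t_a(x)+\frac12\}$ has the homotopy type of $X_a\times\partial X_a$. By the K\"unneth formula, the restriction of the propagator to $F$ differs from a form as in \eqref{far} by an exact form $d\gamma$. Let $\chi$ be supported in $F$ and equal to $1$ where $t_a(y)\geq t_a(x)+1$. Subtract $d(\chi\gamma)$, and make the opposite change on the image of $F$ under the exchange of the two points, which is disjoint from $F$.
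\end{proof}

A form on a space of pairs is \emph{split in $x$} on a subset of $\widehat X_a$ if, for $x$ in this subset, it equals $\eta_a^0(x)\wedge\alpha+\beta$, where $\alpha$ and $\beta$ involve only $y$ and the parameters. The forms $\alpha$ and $\beta$ are then unique.

Consider a bundle with fiber $\widehat X_a$ obtained from $E$ by letting some of the coordinates whose sites lie in $X_a$ vary. A pair $(\eta,\omega)$ of closed forms, on this bundle and on its fiberwise space of pairs, is \emph{standard on the neck} if
\begin{itemize}
\item $\eta=\eta_a^0$ on $\{t_a\geq-2\}$;
\item $\omega$ is regular;
\item where $\max(t_a(x),t_a(y))\geq0$, the form $\omega$ equals $\omega_a^0$, with $\eta_a^0$ replaced by $\eta$ at any point that has $t_a<-2$.
\end{itemize}
The last condition makes sense by \eqref{far}.

\subsection{The form attached to one box}

Let $M_v\to B_v$ be obtained from $E$ by setting all the coordinates outside $B_v$ to zero, and by restricting the fibers to $\widehat X_v$ if $v\neq0$. For each child $a$ of $v$, this bundle contains the product $\widehat X_a\times B_v$.

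\begin{lm}\label{onebox}
For $v\neq0$, there is a pair $(\eta'_v,\omega''_v)$ on $M_v$ that is standard on the neck, such that $\eta'_v=c_a\eta_a^0+\kappa_a$ on $\widehat X_a\times B_v$ for each child $a$, with $c_a\in\R$ and $\kappa_a\in\Omega^1(B_v)$.
\end{lm}

\begin{proof}
The monodromy acts trivially on $H^1(\widehat X_v)$, since this group injects into the cohomology of the boundary. A point of the neck gives a section of $M_v$. So $[\eta_v^0]$ extends to a class on $M_v$ that vanishes on this section. By the K\"unneth formula, this class restricts to $[\eta_v^0]$ on the neck, and to some $c_a[\eta_a^0]+[\kappa_a]$ on each $\widehat X_a\times B_v$. Choose a representative $\eta'_v$ with these restrictions.

The conditions now prescribe a closed form on a neighborhood of the set $\{\max(t_v(x),t_v(y))\geq0\}$. Extend it to an antisymmetric form $\omega_1$, not necessarily closed, that equals $\omega_\Delta$ near the diagonal. Then $d\omega_1$ is a closed $3$-form with compact support on the fiberwise square of $\{t_v<0\}$.

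By Poincar\'e duality, the compactly supported cohomology of the fiber $\{t_v<0\}$ vanishes in degrees $0$ and $1$. That of its square vanishes below degree $4$, and the Serre spectral sequence gives the same vanishing for the total space. Hence $d\omega_1=d\gamma$, where $\gamma$ is a compactly supported form on the fiberwise square, which we may take antisymmetric. Set $\omega''_v=\omega_1-\gamma$.
\end{proof}

For $v=0$, let $\omega''_0$ be any regular propagator of $M_0$. For each $a\neq0$, choose a function $\chi_a$ that equals $1$ on $X_a(N+2)$ and is supported in the interior of $\widehat X_a$.

\begin{lm}\label{norm}
The form $\omega''_v$ can be replaced with a form
\[\omega'_v=\sum_{a\text{ child of }v}\chi_a(x)\chi_a(y)\,\omega_a^0+\lambda_v\]
with the same properties, such that, for each child $a$, the form $\lambda_v$ is split in $x$ on $X_a(N)$ and split in $y$ on $X_a(N)$.
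\end{lm}

\begin{proof}
The span of $1$ and $\eta_a^0$ is a deformation retract of the de Rham complex of the compact manifold $X_a(N+1)$. So there are a projection $\Pi_a$ onto this span and an operator $h_a$, both continuous in the $C^\infty$ topology, such that
\[dh_a+h_ad=1-\Pi_a,\qquad h_a(1)=h_a(\eta_a^0)=0.\]
Choose $\chi'_a$ equal to $1$ on $X_a(N)$ and supported in the interior of $X_a(N+1)$. Set $H=\sum_a\chi'_ah_a$ and $Q=1-dH-Hd$. Let $Q_x$ and $Q_y$ be the operator $Q$ acting in the first and in the second variable. These two operators commute with each other and with $d$. The image of $Q_x$ is split in $x$ on each $X_a(N)$. Moreover, $Q_x$ fixes every form that is split in $x$ on each $X_a(N+1)$.

Set
\[\theta=\omega''_v-\sum_a\chi_a(x)\chi_a(y)\,\omega_a^0.\]
By regularity, $\theta$ extends smoothly across the diagonal wherever one of the points lies in some $X_a(N+1)$. So $\lambda_v=Q_xQ_y\theta$ is well defined. It is antisymmetric and split as required, and $\lambda_v-\theta$ is smooth across the diagonal.

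For $x\in X_a(N+1)$, we have $d\theta=-d\chi_a(y)\wedge\omega_a^0$, which is split in $x$ by \eqref{far}. The same holds in the variable $y$. Therefore $d\lambda_v=Q_xQ_yd\theta=d\theta$, and $\omega'_v$ is closed and regular.

It remains to check the outer boundary conditions. If $v\neq0$ and $t_v(y)\geq0$, then $\theta=\eta'_v(x)\wedge\xi_v(y)+\zeta_v(y)$ for $x\in X_a(N+1)$. This form is split in $x$ by Lemma \ref{onebox}, so $\lambda_v=\theta$ there. If $v=0$, the restriction of $\theta$ to the face $y=\infty$ does not involve $x$, so it is not changed either. The conditions on $x$ follow by antisymmetry.
\end{proof}

\subsection{Proof of Lemma \ref{exist}}

We proceed from the leaves to the root. For each $v\neq0$, we construct a pair $(\eta_v,\omega_v)$ that is standard on the neck, on the bundle with fiber $\widehat X_v$ in which all the coordinates with sites in $X_v$ vary. For $v=0$, the same construction gives a propagator $\omega_0$ of $E$.

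Assume that these pairs have been constructed for the children $a$ of $v$. For a form that is split on the sets $X_a(N)$, let $\Phi$ denote the substitution of $\eta_a$ for $\eta_a^0$ at each point that lies in $X_a(N)$. It changes nothing at points with $t_a\geq-2$, so it produces a smooth form on the larger bundle. It commutes with $d$, because $\eta_a$ and $\eta_a^0$ are closed. Set
\[\eta_v=\Phi\eta'_v,\qquad\omega_v=\sum_a\chi_a(x)\chi_a(y)\,\omega_a+\Phi\lambda_v.\]

If both points lie in the same $X_a(N)$, then $\lambda_v=\omega'_v-\omega_a^0$ is closed and smooth across the diagonal. So $\omega_v=\omega_a+\Phi\lambda_v$ is closed and regular there. If the two points do not lie in the same $X_a(1)$, then $\omega_v=\Phi\omega'_v$, because the pairs $(\eta_a,\omega_a)$ are standard on their necks. So $\omega_v$ is closed and regular everywhere, and it inherits the outer boundary conditions of $\omega'_v$. This completes the induction.

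Let us check that $\omega=\omega_0$ is admissible. Fix a cut. Condition 1 of Definition \ref{adm} follows from Lemma \ref{onebox} and the definition of $\eta_v$. For condition 2, set $\omega^{[v]}=\Phi\lambda_v$ if both points lie in $W_a$ for the same child $a$ of $v$, and $\omega^{[v]}=\omega_v$ otherwise. In the first case $\omega_v=\omega^{[v]}+\omega_a$, so $\omega$ is the sum of the forms $\omega^{[v]}$ over the boxes $v$ with $x,y\in W_v$. The three required descriptions hold for the following reasons.
\begin{itemize}
\item If $x,y\in U_v$, then $\omega^{[v]}=\omega'_v$, which is $v$-local.
\item If $x\in W_a$ and $y\in U_v$, then $t_a(y)\geq t_a(x)+1$. By \eqref{far} and Lemma \ref{norm}, the form $\omega'_v$ is split in $x$ there, and $\omega^{[v]}=\Phi\omega'_v$.
\item If $x\in W_a$ and $y\in W_b$, then $\omega^{[v]}=\Phi\lambda_v$, and $\lambda_v$ is split in both variables.
\end{itemize}
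This proves Lemma \ref{exist}, and completes the proofs of Theorems \ref{top} and \ref{main}.\qed

\begin{thebibliography}{CCL}
\bibitem[AF]{AF} D.~Altsch\"uler and L.~Freidel, \emph{Vassiliev knot invariants and Chern--Simons perturbation theory to all orders}, Comm. Math. Phys. 187 (1997).
\bibitem[AT]{AT} G.~Arone and V.~Turchin, \emph{Graph-complexes computing the rational homotopy of high dimensional analogues of spaces of long knots}, Ann. Inst. Fourier 65 (2015).
\bibitem[BN]{BN} D.~Bar-Natan, \emph{On the Vassiliev knot invariants}, Topology 34 (1995).
\bibitem[BR]{BR} B.~Bollob\'as and O.~Riordan, \emph{Linearized chord diagrams and an upper bound for Vassiliev invariants}, J. Knot Theory Ramifications 9 (2000).
\bibitem[Bo]{Bo} M.~Borinsky, \emph{On the Euler characteristic of the commutative graph complex and the top-weight cohomology of the moduli space of curves}, preprint (2024).
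\bibitem[BT]{BT} R.~Bott and C.~Taubes, \emph{On the self-linking of knots}, J. Math. Phys. 35 (1994).
\bibitem[Bu]{Bu} R.~Budney, \emph{Topology of knot spaces in dimension 3}, Proc. London Math. Soc. 101 (2010).
\bibitem[CCL]{CCL} A.~Cattaneo, P.~Cotta-Ramusino and R.~Longoni, \emph{Configuration spaces and Vassiliev classes in any dimension}, Algebr. Geom. Topol. 2 (2002).
\bibitem[CD]{CD} S.~Chmutov and S.~Duzhin, \emph{An upper bound for the number of Vassiliev knot invariants}, J. Knot Theory Ramifications 3 (1994).
\bibitem[Co]{Co} F.~Cohen, \emph{The homology of $\mathcal C_{n+1}$-spaces, $n\geq0$}, in Lecture Notes in Math. 533, Springer (1976).
\bibitem[Ha1]{Ha1} A.~Hatcher, \emph{A proof of the Smale conjecture, $\mathrm{Diff}(S^3)\simeq O(4)$}, Ann. of Math. 117 (1983).
\bibitem[Ha2]{Ha2} A.~Hatcher, \emph{Topological moduli spaces of knots}, preprint (2002).
\bibitem[Ir]{Ir} D.~Irikura, \emph{Infinite-dimensionality of the rational homotopy groups of the space of long embeddings of codimension 2}, arXiv:2606.01903.
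\bibitem[Ko]{Ko} M.~Kontsevich, \emph{Vassiliev's knot invariants}, Adv. Soviet Math. 16 (1993).
\bibitem[KT]{KT} G.~Kuperberg and D.~Thurston, \emph{Perturbative 3-manifold invariants by cut-and-paste topology}, arXiv:math/9912167.
\bibitem[LT]{LT} P.~Lambrechts and V.~Turchin, \emph{Homotopy graph-complex for configuration and knot spaces}, Trans. Amer. Math. Soc. 361 (2009).
\bibitem[LTV]{LTV} P.~Lambrechts, V.~Turchin and I.~Voli\'c, \emph{The rational homology of spaces of long knots in codimension $>2$}, Geom. Topol. 14 (2010).
\bibitem[Les]{Les} C.~Lescop, \emph{Invariants of links and 3-manifolds from graph configurations}, arXiv:2001.09929.
\bibitem[Le]{Le} D.~Leturcq, \emph{Generalized Bott--Cattaneo--Rossi invariants in terms of Alexander polynomials}, arXiv preprint (2020).
\bibitem[Sa]{Sa} K.~Sakai, \emph{An integral expression of the first nontrivial one-cocycle of the space of long knots in $\R^3$}, Pacific J. Math. 250 (2011).
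\bibitem[Si]{Si} D.~Sinha, \emph{Operads and knot spaces}, J. Amer. Math. Soc. 19 (2006).
\bibitem[St]{St} A.~Stoimenow, \emph{Enumeration of chord diagrams and an upper bound for Vassiliev invariants}, J. Knot Theory Ramifications 7 (1998).
\bibitem[Th]{Th} D.~Thurston, \emph{Integral expressions for the Vassiliev knot invariants}, arXiv:math/9901110.
\bibitem[Tu]{Tu} V.~Turchin, \emph{Hodge-type decomposition in the homology of long knots}, J. Topol. 3 (2010).
\bibitem[TW]{TW} V.~Turchin and T.~Willwacher, \emph{Commutative hairy graphs and representations of $\mathrm{Out}(F_r)$}, J. Topol. 10 (2017).
\bibitem[Va]{Va} V.~Vassiliev, \emph{Cohomology of knot spaces}, Adv. Soviet Math. 1 (1990).
\bibitem[Yo]{Yo} L.~Yoshioka, \emph{Some non-trivial cycles of the space of long embeddings detected by configuration space integrals using $g$-loop graphs}, preprint (2025).
\bibitem[Za]{Za} D.~Zagier, \emph{Vassiliev invariants and a strange identity related to the Dedekind eta-function}, Topology 40 (2001).
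\end{thebibliography}
\end{document}
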